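\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Gradient bounds for the Aviles--Giga problem]{A maximum principle and uniform gradient bounds for the Aviles--Giga problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study critical points of the Aviles--Giga functional, a model for folds in smectic liquid crystals and thin films, in dimensions $d\ge2$. Although the Euler--Lagrange equation is of fourth order, the quantity $|\nabla u|^2+\e|\Delta u|$ obeys a maximum principle above the level $d$. We deduce that in smooth bounded domains of dimension two or three, all critical points with prescribed clamped data, and in particular the minimizers, are Lipschitz up to the boundary uniformly in $\e$. In every dimension, we show that weak solutions are smooth and satisfy an interior gradient estimate independent of $\e$. Explicit bounds are obtained for periodic solutions and in the limit $\e\to0$.
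\end{abstract}
\maketitle

\section{Introduction}

Patterns with a preferred slope or spacing tend to break into flat pieces that meet along sharp folds. This is seen in smectic liquid crystals \cite{AG87}, in blisters of compressed thin films \cite{OG94}, and in convection rolls far from onset \cite{EINP00}. A model common to these situations is the Aviles--Giga functional
\[
E_\e(u)=\int_\Omega \e|\Delta u|^2+\frac1\e\big(1-|\nabla u|^2\big)^2 .
\]
Here $\Omega\subset\R^d$, $d\ge2$, is a domain, $u$ is a scalar function, and $\e>0$ is the width of a fold. The critical points of $E_\e$ solve
\begin{equation}\label{AG}
\e^2\Delta^2u=2\nabla\cdot\A(\nabla u),\qquad \A(\xi)=(|\xi|^2-1)\xi ,
\end{equation}
to which we refer as (AG). Replacing $|\Delta u|^2$ by $|D^2u|^2$ in $E_\e$ leads to the same equation. A \emph{weak solution} is a function $u\in H^2(\Omega)\cap W^{1,4}(\Omega)$ that satisfies \eqref{AG} in the sense of distributions. The classical boundary condition is $u=0$, $\partial_\nu u=-1$ on $\partial\Omega$, with $\nu$ the outward unit normal.

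We first recall what is known about (AG) as $\e\to0$. In the plane, lower bounds for the energy of a fold were found by Jin--Kohn \cite{JK00} and Aviles--Giga \cite{AG99}. Ambrosio--De Lellis--Mantegazza \cite{ADM99} and DeSimone--Kohn--M\"uller--Otto \cite{DKMO01} proved that sequences of bounded energy have strongly convergent gradients along subsequences. Matching upper bounds for limits with $BV$ gradient are due to Conti--De Lellis \cite{CD07} and Poliakovsky \cite{P07}. As to minimizers, their limit was identified in a disc by Jabin--Otto--Perthame \cite{JOP02} and in an ellipse by Marconi \cite{M21}. In a ball of dimension $d\ge4$, they are radial by Ignat--Nahon--Nguyen \cite{INN25}.

The functional $E_\e$ is a Ginzburg--Landau energy restricted to gradient fields $m=\nabla u$. Without this restriction, the maximum principle bounds $|m|$ uniformly in $\e$, and the estimate $|\nabla m|\le C/\e$ follows. These two facts are the starting point of the theory of Bethuel--Brezis--H\'elein \cite{BBH94}. For gradient fields the argument fails, because the constraint brings a nonlocal Lagrange multiplier into the equation for $m$, and the energy controls $\nabla u$ only in $L^4$. This leaves a basic question.

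\begin{quote}
\emph{Are the gradients of the minimizers of $E_\e$ bounded uniformly in $\e$?}
\end{quote}

To our knowledge, this question has been open for general domains, even in the plane. The closest results we know are the following. Bronsard--Colinet--Stantejsky \cite{BCS24} obtained a uniform bound for planar Ginzburg--Landau minimizers when the divergence is penalized with a fixed weight instead of being constrained. Li--Qiao--Tang \cite{LQT17} obtained gradient bounds for the gradient flow of $E_\e$ in dimensions $d\le3$, with constants that grow as $\e\to0$.

In this paper we answer the question affirmatively in dimensions two and three, and in the interior in every dimension. The idea comes from chemotaxis. For logarithmic Keller--Segel systems, Ahn--Kang--Lee \cite{AKL21} add a multiple of $|\nabla\log v|^2$ to a normalized cell density, $v$ being the signal. The multiple is chosen so that the first-order coupling terms merge into a drift. The Hessian term from Bochner's formula then absorbs the remaining Laplacian, and the maximum principle applies to the sum. Related comparison functions appear in Winkler \cite{W10} and Jiang \cite{J26}.

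We let $\e\Delta u$ play the part of the density. Since it has no sign, we need two functions,
\[
z_\pm=|\nabla u|^2\pm\e\Delta u,\qquad z=\max\{z_+,z_-\}=|\nabla u|^2+\e|\Delta u| .
\]
They satisfy
\begin{equation}\label{ZEQ}
\e^2\Delta z_\pm\mp2\e\nabla u\cdot\nabla z_\pm=2\e^2|D^2u|^2\pm2(|\nabla u|^2-1)\,\e\Delta u .
\end{equation}
The last term has the wrong sign where $|\nabla u|<1$, but the Hessian term dominates it as soon as $z>d$. The equations $z_\pm=1$ are the self-dual equations of Ercolani--Indik--Newell--Passot \cite{EINP00}, who observed that they imply (AG) in the plane up to a curvature term. The identity \eqref{ZEQ} is a form of that factorization, which we use here for arbitrary solutions.

Two difficulties are absent from \cite{AKL21}. The drift in \eqref{ZEQ} is of size $1/\e$, which obstructs localization. We overcome this by adding the estimates for $z_+$ and $z_-$, whose drifts are opposite. Moreover, $z$ satisfies no usable boundary condition in the clamped problem. We bound it on $\partial\Omega$ by inserting a barrier into an exponential test function. Nonlinear test functions for higher-order equations go back to Frehse \cite{F70}.

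Our first result concerns the clamped problem, with data of the following kind.

\begin{assumption}\label{ASS}
$\Omega\subset\R^d$ is a bounded domain with smooth boundary, and $g\in C^\infty(\overline\Omega)$.
\end{assumption}

The classical boundary condition reads $u-g\in H^2_0(\Omega)$ with $g=\dist(\cdot,\partial\Omega)$ near $\partial\Omega$.

\begin{theorem}\label{THM1}
Let $d\in\{2,3\}$ and let Assumption~\ref{ASS} hold. There are $\e_0>0$ and $C>0$, depending only on $\Omega$ and $g$, with the following property. If $0<\e\le\e_0$, then every weak solution of \eqref{AG} with $u-g\in H^2_0(\Omega)$ belongs to $C^\infty(\overline\Omega)$ and satisfies
\begin{equation}\label{MAIN}
\|\nabla u\|_{L^\infty(\Omega)}+\e\|D^2u\|_{L^\infty(\Omega)}\le C .
\end{equation}
\end{theorem}

\begin{remark}
Theorem~\ref{THM1} requires neither minimality nor a bound on the energy, and $\Omega$ need not be convex. For planar solutions of bounded energy, it upgrades the compactness of \cite{ADM99,DKMO01} to compactness in $W^{1,q}(\Omega)$ for every $q<\infty$.
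\end{remark}

We next turn to arbitrary dimensions. For $d\ge5$ the equation is supercritical, since $H^2$ does not embed into $W^{1,4}$, so smoothness is an issue even for fixed $\e$.

\begin{theorem}\label{THM2}
Let $d\ge2$ and $\e>0$. Every weak solution of \eqref{AG} is smooth in $\Omega$. Moreover, there is $C=C(d)$ such that for every ball $B_R\subset\Omega$,
\begin{align}
\sup_{B_{R/2}}z&\le C\Big(1+\fint_{B_R}z\Big),\label{INT1}\\
\sup_{B_{R/4}}z&\le C\Big(1+\frac{\e^2+(\osc_{B_R}u)^2}{R^2}\Big).\label{INT2}
\end{align}
\end{theorem}

\begin{remark}
Minimizers with clamped data satisfy $E_\e(u)\le E_\e(g)$, so that $\int_\Omega z^2\le C$ for $\e\le1$. By \eqref{INT1}, they are locally Lipschitz uniformly in $\e$ in every dimension. By \eqref{INT2}, entire solutions of at most linear growth have bounded gradient.
\end{remark}

For periodic or Neumann conditions, the bound is explicit.

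\begin{theorem}\label{THM3}
Let $d\ge2$ and $\e>0$. Suppose that one of the following holds:
\begin{itemize}
\item[(i)] $u$ is a weak solution of \eqref{AG} in every ball of $\R^d$, $\nabla u$ is periodic with respect to a lattice, and $u$ is not affine;
\item[(ii)] $\Omega$ is smooth, bounded and convex, and $u\in C^4(\overline\Omega)$ solves \eqref{AG} with $\partial_\nu u=\partial_\nu\Delta u=0$ on $\partial\Omega$.
\end{itemize}
Then $|\nabla u|^2+\e|\Delta u|\le d$ everywhere.
\end{theorem}

Our last result says that the same constant emerges as $\e\to0$, whatever the boundary condition.

\begin{theorem}\label{THM4}
Let $d\ge2$, and let $u_\e$ be weak solutions of \eqref{AG} in $\Omega$ with $\e E_\e(u_\e)\to0$ as $\e\to0$. Then, for every compact set $K\subset\Omega$,
\[
\limsup_{\e\to0}\ \sup_K\big(|\nabla u_\e|^2+\e|\Delta u_\e|\big)\le d .
\]
\end{theorem}

\begin{remark}
Theorem~\ref{THM4} applies to the minimizers under the classical boundary condition. Indeed, mollifying the distance function at scale $\sqrt\e$ away from $\partial\Omega$ gives competitors with $\e E_\e\to0$. The one-dimensional fold $u=\e\log\cosh(x_1/\e)$ has $z\equiv1$, and we do not know the best constant for $d\ge2$. We also do not know whether \eqref{MAIN} holds up to the boundary for $d\ge4$.
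\end{remark}

Section~\ref{SEC2} contains the local regularity theory. In Section~\ref{SEC3} we establish the maximum principle and prove Theorem~\ref{THM1}. Theorems~\ref{THM2} and~\ref{THM3} are proved in Section~\ref{SEC4}, and Theorem~\ref{THM4} in Section~\ref{SEC5}. The letters $c$ and $C$ stand for positive constants whose values may vary. They are independent of $\e$ unless stated otherwise.

\section{Local regularity}\label{SEC2}

This section collects the regularity statements that follow from linear theory. We use the local estimate for the clamped plate (see \cite{ADN59} and \cite[Chapter~2]{GGS10}). Let $D$ be a smooth domain, and let $U\in H^2(D\cap B_r)$ solve $\Delta^2U=\nabla\cdot F$ with $U=|\nabla U|=0$ on the possibly empty set $\partial D\cap B_r$. Then, for $r'<r$, $1<p<\infty$ and integers $k\ge0$,
\begin{equation}\label{LIN}
\|U\|_{W^{k+3,p}(D\cap B_{r'})}\le C\big(\|F\|_{W^{k,p}(D\cap B_r)}+\|U\|_{H^2(D\cap B_r)}\big).
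\end{equation}
The constant depends only on $d,k,p,r,r'$ and on bounds for the local charts of $\partial D$.

In low dimensions, an energy bound on a ball of radius comparable to $\e$ gives a pointwise bound.

\begin{lemma}\label{LEM1}
Let $d\in\{2,3\}$, let Assumption~\ref{ASS} hold, and let $0<\e\le1$. Every weak solution with $u-g\in H^2_0(\Omega)$ belongs to $C^\infty(\overline\Omega)$. If $x_0\in\overline\Omega$ and
\begin{equation}\label{LOCEN}
\int_{\Omega\cap B_{4\e}(x_0)}\e^2|\Delta u|^2+|\nabla u|^4\le M\e^d ,
\end{equation}
then $|\nabla u(x_0)|+\e|D^2u(x_0)|\le C(M,\Omega,g)$.
\end{lemma}

\begin{proof}
Set $D=(\Omega-x_0)/\e$, $U(y)=\e^{-1}(u-g)(x_0+\e y)$ and $G(y)=\e^{-1}g(x_0+\e y)$. The charts of $\partial D$ and the derivatives of $G$ of positive order are bounded uniformly in $\e$ and $x_0$. We have
\[
\Delta^2U=\nabla\cdot F,\qquad F=2\A(\nabla U+\nabla G)-\nabla\Delta G .
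\]
Extended by zero, $U$ lies in $H^2(B_4)$, and \eqref{LOCEN} bounds $\nabla U$ and $\Delta U$ in $L^2(B_4)$. If $\partial D$ meets $B_3$, then $U$ vanishes on a fixed fraction of $B_4$. Otherwise we subtract from $U$ its mean over $B_4$. In both cases, Poincar\'e's inequality and the interior estimate for the Laplacian bound $U$ in $H^2(B_3)$.

Since $d\le3$, this bounds $\nabla U$ in $L^6$ and $F$ in $L^2$. By \eqref{LIN}, $U$ is bounded in $H^3(D\cap B_2)$. Hence $\nabla U$ is bounded in $L^\infty\cap W^{1,6}$ there, and $F$ in $W^{1,6}$. A second application of \eqref{LIN} bounds $U$ in $W^{4,6}(D\cap B_1)$, which embeds into $C^3$. This gives the estimate. Since \eqref{LOCEN} always holds for some $M$, further applications give smoothness.
\end{proof}

In high dimensions, the same bootstrap needs a nonlinearity of slower growth.

\begin{lemma}\label{LEM2}
Let $d\ge2$, let $\mathcal B:\R^d\to\R^d$ be smooth, and let $u\in H^2_{\rm loc}(\Omega)$ solve $\e^2\Delta^2u=\nabla\cdot\mathcal B(\nabla u)$. If $\nabla u$ is locally bounded, or if $|\mathcal B(\xi)|\le C(1+|\xi|^{1+2/d})$, then $u$ is smooth.
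\end{lemma}

\begin{proof}
If $\nabla u$ is locally bounded, then \eqref{LIN} gives $u\in W^{3,p}_{\rm loc}$ for all $p<\infty$, and smoothness follows by induction on $k$.

Assume the growth bound. By Sobolev's inequality, $\nabla u\in L^q_{\rm loc}$ with $q=2+2/d$. Whenever this holds for some $q\ge2+2/d$, \eqref{LIN} gives $\nabla u\in W^{2,qd/(d+2)}_{\rm loc}$. Since
\[
\frac{d+2}{qd}-\frac2d\le\frac1q-\frac1d ,
\]
finitely many such steps show that $\nabla u$ is locally bounded.
\end{proof}

\section{Gradient bounds up to the boundary}\label{SEC3}

The proof of Theorem~\ref{THM1} has two parts. The maximum principle reduces the problem to $\partial\Omega$, and a barrier argument bounds $z$ there. We write $s=|\nabla u|$ and $w=\e\Delta u$.

\begin{proposition}\label{PROP1}
Let $u$ be a smooth solution of \eqref{AG} in a domain $\Omega\subset\R^d$, and suppose that $M=\sup_\Omega z$ is finite and larger than $d$. Then $u$ is affine in each of the following cases:
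\begin{itemize}
\item[(i)] $z(x_0)=M$ for some $x_0\in\Omega$;
\item[(ii)] $\Omega$ is smooth, $u\in C^3(\overline\Omega)$, and $z(x_0)=M$ for some $x_0\in\partial\Omega$ at which $\partial_\nu z_+\le0$ and $\partial_\nu z_-\le0$.
\end{itemize}
\end{proposition}

\begin{proof}
Bochner's formula and \eqref{AG} give
\begin{align*}
\e^2\Delta s^2&=2\e^2|D^2u|^2+2\e\nabla u\cdot\nabla w,\\
\e^2\Delta w&=2(s^2-1)w+2\e\nabla u\cdot\nabla s^2 .
\end{align*}
Their sum and difference are \eqref{ZEQ}.

Replacing $u$ by $-u$ exchanges $z_+$ and $z_-$, so we may assume $z_+(x_0)=M$. Set
\[
h=\frac wd+s^2-1\ \ge\ \frac{z_+}d-1 .
\]
Since $\e^2|D^2u|^2\ge w^2/d$ and $2w=z_+-z_-$, \eqref{ZEQ} yields
\begin{equation}\label{COOP}
\e^2\Delta z_+-2\e\nabla u\cdot\nabla z_+\ge2hw=h(z_+-z_-).
\end{equation}
In the open set $\{z_+>d\}$ we have $h>0$, and $z_-\le M$ everywhere. Hence $Z=z_+-M\le0$ satisfies
\[
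\e^2\Delta Z-2\e\nabla u\cdot\nabla Z-hZ\ge0\qquad\text{in }\{z_+>d\}.
\]
In case (ii), Hopf's lemma shows that $Z$ vanishes at an interior point. Thus, in both cases, $\{Z=0\}\cap\Omega$ is nonempty. It is closed in $\Omega$, and it is open by the strong maximum principle. Therefore $z_+\equiv M$.

Now $z_-\le M$ gives $w\ge0$, while \eqref{COOP} gives $hw\le0$. So $w\equiv0$, and \eqref{ZEQ} shows that $D^2u\equiv0$.
\end{proof}

The next lemma verifies \eqref{LOCEN} at boundary points.

\begin{lemma}\label{LEM3}
Let $d\in\{2,3\}$ and let Assumption~\ref{ASS} hold. There are $\e_0\in(0,1]$ and $M>0$, depending only on $\Omega$ and $g$, such that for $0<\e\le\e_0$ every weak solution with $u-g\in H^2_0(\Omega)$ satisfies \eqref{LOCEN} at every $x_0\in\partial\Omega$.
\end{lemma}

\begin{proof}
By Lemma~\ref{LEM1}, $u\in C^\infty(\overline\Omega)$. Let $r_0\in(0,1]$ be a uniform exterior ball radius for $\Omega$, and take $\e_0=r_0$.

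\emph{Step 1: the barrier.} Let $B_{r_0}(x_*)$ be an exterior ball touching $\partial\Omega$ at $x_0$. Set $\rho=|x-x_*|-r_0$, so that $0\le\rho\le|x-x_0|$ in $\overline\Omega$. Define
\[
\beta=\Psi(\rho),\qquad \Psi(\rho)=r_0\log\Big(1+\frac\rho{r_0}\Big)+\e\log\Big(1+\frac\rho\e\Big),
\]
and
\[
\Gamma=-\Psi''(\rho)=\frac{r_0}{(r_0+\rho)^2}+\frac\e{(\e+\rho)^2},\qquad \ell=\e+|x-x_0| .
\]
Using $\e\le r_0$, we have in $\overline\Omega$
\begin{equation}\label{GAM}
c\le\Psi'\le2,\qquad c\le\Gamma\le\frac2\e,\qquad \frac{\Psi'}{r_0+\rho}\le\Gamma,\qquad \frac\e{\ell^2}\le\Gamma .
\end{equation}
Consequently $|D^2\beta|\le C\Gamma$ and, since $d\le3$,
\[
\nabla\cdot(|\nabla\beta|^2\nabla\beta)=(\Psi')^2\Big(3\Psi''+(d-1)\frac{\Psi'}{r_0+\rho}\Big)\le-c\Gamma .
\]
Let $\psi_\pm=\pm g+L\beta$, where $L\ge1$ will be large. Until $L$ is fixed, $c$ and $C$ do not depend on it. The Jacobian of $\A$ is $(|\xi|^2-1)I+2\xi\otimes\xi$, so
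\[
\nabla\cdot\A(\nabla\psi_\pm)=L^3\nabla\cdot(|\nabla\beta|^2\nabla\beta)+O(L^2\Gamma).
\]
Thus, for all large $L$,
\begin{equation}\label{BAR}
2\le cL\le|\nabla\psi_\pm|\le CL,\qquad|\Delta\psi_\pm|\le CL\Gamma,\qquad-\nabla\cdot\A(\nabla\psi_\pm)\ge cL^3\Gamma .
\end{equation}

\emph{Step 2: the test function.} Put
\[
\lambda=\frac1{12\e},\qquad\omega=\Big(1+\frac{|x-x_0|^2}{\e^2}\Big)^{-d},\qquad f_\pm=\omega\,e^{\lambda(\pm u-\psi_\pm)} .
\]
Note that $|\nabla\omega|\le C\omega/\ell$, $|\Delta\omega|\le C\omega/\ell^2$ and $\int_{\partial\Omega}\omega\le C\e^{d-1}$. The function
\[
f_+-f_-=2\omega e^{-\lambda L\beta}\sinh\big(\lambda(u-g)\big)
\]
vanishes on $\partial\Omega$ together with its gradient. Testing \eqref{AG} with it and using that $\A$ is odd, we obtain
\begin{equation}\label{TEST}
\sum_\pm\int_\Omega\e^2\Delta(\pm u)\,\Delta f_\pm+2\A(\pm\nabla u)\cdot\nabla f_\pm=0 .
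\end{equation}
We fix one sign and write $V=\pm u$, $\psi=\psi_\pm$, $f=f_\pm$ and $\xi=\nabla V-\nabla\psi$.

For the fourth-order term, we compute $\Delta f=\lambda f(\Delta V+J)$ with
\[
J=-\Delta\psi+\lambda|\xi|^2+\frac{2\xi\cdot\nabla\omega}\omega+\frac{\Delta\omega}{\lambda\omega}.
\]
Young's inequality, \eqref{GAM} and \eqref{BAR} give $|J|\le2\lambda|\xi|^2+CL\Gamma$. We now use $\Delta V(\Delta V+J)\ge\frac12|\Delta V|^2-\frac12J^2$, together with $4\lambda^2\e^2=\frac1{36}$ and $\lambda\e^2\Gamma^2\le\Gamma$, to get
\begin{equation}\label{T1}
\e^2\Delta V\Delta f\ge f\Big(\frac\lambda2\e^2|\Delta u|^2-\frac\lambda{36}|\xi|^4-CL^2\Gamma\Big).
\end{equation}

For the second-order term, let $S=|\nabla V|^2+|\nabla\psi|^2$. Then $S\ge4$, $S\ge cL^2$ and $\frac12|\xi|^2\le S\le2|\xi|^2+CL^2$. The identity
\[
(|a|^2a-|b|^2b)\cdot(a-b)=\tfrac12(|a|^2+|b|^2)|a-b|^2+\tfrac12(|a|^2-|b|^2)^2
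\]
gives $(\A(\nabla V)-\A(\nabla\psi))\cdot\xi\ge\frac14S|\xi|^2$. We also have $|\A(\nabla V)-\A(\nabla\psi)|\le3S|\xi|$. Hence
\begin{align*}
2\big(\A(\nabla V)-\A(\nabla\psi)\big)\cdot\nabla f
&\ge f\Big(\frac\lambda2S|\xi|^2-\frac{CS|\xi|}\ell\Big)
\ge f\Big(\frac\lambda4S|\xi|^2-\frac{CS\e}{\ell^2}\Big)\\
&\ge f\Big(\frac\lambda4S|\xi|^2-C\lambda|\xi|^2-CL^2\Gamma\Big).
\end{align*}
For large $L$, the term $C\lambda|\xi|^2$ is at most $\frac\lambda8S|\xi|^2$. Therefore
\begin{equation}\label{T2}
2\big(\A(\nabla V)-\A(\nabla\psi)\big)\cdot\nabla f\ge f\Big(\frac\lambda{16}|\xi|^4-CL^2\Gamma\Big).
\end{equation}
Finally, $f\le\omega$ on $\partial\Omega$. An integration by parts and \eqref{BAR} thus give
\begin{equation}\label{T3}
2\int_\Omega\A(\nabla\psi)\cdot\nabla f\ge cL^3\int_\Omega f\,\Gamma-CL^3\e^{d-1}.
\end{equation}

\emph{Step 3: conclusion.} We fix $L$ so large that the first term on the right of \eqref{T3} absorbs the terms $CL^2\Gamma$ in \eqref{T1} and \eqref{T2}. Since $\frac1{16}>\frac1{36}$, dividing \eqref{TEST} by $\lambda$ leads to
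\[
\sum_\pm\int_\Omega f_\pm\Big(\e^2|\Delta u|^2+|{\pm\nabla u}-\nabla\psi_\pm|^4\Big)\le C\e^d .
\]
In $\Omega\cap B_{4\e}(x_0)$ we have $\beta\le8\e$, and so
\[
\max\{f_+,f_-\}\ge\omega e^{-\lambda L\beta}\ge17^{-d}e^{-L}.
\]
As $|\nabla\psi_\pm|\le C$, \eqref{LOCEN} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM1}]
By Lemmas~\ref{LEM1} and~\ref{LEM3}, $u\in C^\infty(\overline\Omega)$ and $z\le C$ on $\partial\Omega$. If $z$ has an interior global maximum larger than $d$, then $u$ is affine by Proposition~\ref{PROP1}, and $z$ is constant. In every case,
\[
\max_{\overline\Omega}z\le\max\Big\{d,\ \max_{\partial\Omega}z\Big\}\le C .
\]
In particular, \eqref{LOCEN} holds at every $x_0\in\overline\Omega$ with a constant depending only on $\Omega$ and $g$. Lemma~\ref{LEM1} then gives \eqref{MAIN}.
\end{proof}

\section{Gradient bounds in all dimensions}\label{SEC4}

We now localize the maximum principle, in order to prove Theorems~\ref{THM2} and~\ref{THM3}. Weak solutions will be approximated by solutions of equations covered by Lemma~\ref{LEM2}, so we work with a class of nonlinearities that share the structure \eqref{ZEQ}.

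We call $P\in C^\infty([0,\infty))$ \emph{admissible} if
\begin{equation}\label{ADM}
P(s)=s^2\ \text{ for }s\le2,\qquad\frac{P'(s)}{d\,s}\le P''(s)\le\frac{P'(s)}s\ \text{ for }s>0 .
\end{equation}
To such a function we associate the equation
\begin{equation}\label{GEN}
\e^2\Delta^2u=\nabla\cdot\big(A(|\nabla u|)\nabla u\big),\qquad A(s)=-2+\int_0^s\frac{P'(r)^2}r\,dr .
\end{equation}
The choice $P(s)=s^2$ gives \eqref{AG}. Let $\vartheta=P'(s)/s$. From \eqref{ADM} we get $(sP')'\le2P'$, $P\le sP'$ and $P'P''\le A'$. Hence
\begin{equation}\label{STR}
\vartheta s^2\le2P,\qquad\vartheta P\le(P')^2\le2(A+2).
\end{equation}

For a smooth solution of \eqref{GEN}, we keep the notation $s=|\nabla u|$, $w=\e\Delta u$, and set
\[
z_\pm=P(s)\pm w,\qquad z=P(s)+|w| .
\]
Let $b=\vartheta\nabla u$ and $H$ be the gradient and the Hessian of $\xi\mapsto P(|\xi|)$ at $\xi=\nabla u$, and let $\Q=\tr(H(D^2u)^2)$. By \eqref{ADM}, $\frac\vartheta dI\le H\le\vartheta I$. Since $\nabla\cdot b=\tr(HD^2u)$, it follows that
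\begin{equation}\label{QEST}
\e^2\Q\ge\frac{\vartheta w^2}{d^2},\qquad|\nabla\cdot b|^2\le d\vartheta\Q .
\end{equation}
The relation $sA'=(P')^2$ gives $\nabla u\cdot\nabla A(s)=b\cdot\nabla P(s)$. Therefore
\[
\e^2\Delta P(s)=\e^2\Q+\e b\cdot\nabla w,\qquad\e^2\Delta w=Aw+\e b\cdot\nabla P(s),
\]
and we obtain the analogue of \eqref{ZEQ}:
\begin{equation}\label{ZGEN}
\Delta z_\pm\mp\e^{-1}b\cdot\nabla z_\pm=\Q\pm\e^{-2}Aw .
\end{equation}

The following Caccioppoli inequality does not contain $\e$. Its second case is for use in Section~\ref{SEC5}.

\begin{lemma}\label{LEM4}
Let $u$ be a smooth solution of \eqref{GEN} in $\Omega$. Suppose that
\begin{itemize}
\item[(i)] $P$ is admissible and $k=8d^2+4$, or
\item[(ii)] $P(s)=s^2$ and $k>d$.
\end{itemize}
Set $a=\max\{z-k,0\}$. There are $p_0\ge3$ and $C>0$, depending only on $d$ and $k$, such that for all $p\ge p_0$ and $\zeta\in C_c^\infty(\Omega)$,
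\begin{equation}\label{CACC}
\int|\nabla a^{p/2}|^2\zeta^2\le Cp\int a^{p-1}(a+k)|\nabla\zeta|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Theta(r)=\max\{r-k,0\}^p$. We write $\Theta_\pm$, $\Theta'_\pm$, $\Theta''_\pm$ for the values at $z_\pm$, and put
\[
N=\max\{\Theta'_+,\Theta'_-\}=pa^{p-1},\qquad\Lambda=|\Theta'_+-\Theta'_-|\le N .
\]
Since $z_+-z_-=2w$, and $\Theta'\le\frac a{p-1}\Theta''$ between $z_-$ and $z_+$, we have $w(\Theta'_+-\Theta'_-)=|w|\Lambda$ and
\begin{equation}\label{DIFF}
|\Theta_+-\Theta_-|\le2|w|N,\qquad|\Theta_+-\Theta_-|\le\frac{a\Lambda}{p-1}.
\end{equation}
We multiply \eqref{ZGEN} by $\Theta'_\pm\zeta^2$, integrate by parts, and add the two identities. The drifts enter only through the difference $\Theta_+-\Theta_-$:
\begin{align}
&\sum_\pm\int\Theta''_\pm|\nabla z_\pm|^2\zeta^2+\int\big(N\Q+\e^{-2}A|w|\Lambda\big)\zeta^2\notag\\
&\qquad\le-2\sum_\pm\int\Theta'_\pm\zeta\nabla z_\pm\cdot\nabla\zeta+\frac1\e\int(\Theta_+-\Theta_-)\big(\zeta^2\nabla\cdot b+2\zeta b\cdot\nabla\zeta\big).\label{SUM}
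\end{align}
We claim that there is $\delta=\delta(d,k)\in(0,1)$ such that, for $p\ge p_0(d,k)$,
\begin{equation}\label{CLAIM}
\e^{-1}(\Theta_+-\Theta_-)\nabla\cdot b-\e^{-2}A|w|\Lambda\le(1-\delta)N\Q .
\end{equation}
Both sides vanish where $a=0$, so we assume $a=P(s)+|w|-k>0$.

$\bullet$ Case (i). We take $\delta=\frac12$ and $p_0=16d^3+1$. By \eqref{QEST}, Young's inequality and the product of the two bounds in \eqref{DIFF}, the left side of \eqref{CLAIM} is at most
\[
\frac14N\Q+\e^{-2}\Big(\frac{2d\vartheta a}{p-1}-A\Big)|w|\Lambda .
\]
In view of \eqref{QEST} and $\Lambda\le N$, it suffices to show that
\begin{equation}\label{CASE1}
\frac{2d\vartheta a}{p-1}-A\le\frac{\vartheta|w|}{4d^2}.
\end{equation}
If $s\ge2$, then $A\ge6$, and \eqref{STR} gives $\vartheta P\le3A$. Hence $\vartheta a\le3A+\vartheta|w|$, and \eqref{CASE1} follows. If $s<2$, then $\vartheta=2$, $A\ge-2$, $a\le|w|$ and $|w|\ge8d^2$. The left side of \eqref{CASE1} is then at most $\frac{|w|}{4d^2}+2\le\frac{|w|}{2d^2}$, as required.

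$\bullet$ Case (ii). Now $\nabla\cdot b=2w/\e$, $A=2(s^2-1)$ and $\e^2\Q\ge2w^2/d$. By \eqref{DIFF}, the left side of \eqref{CLAIM} is at most
\[
2\e^{-2}\Big(\frac a{p-1}+1-s^2\Big)|w|\Lambda .
\]
If $s\ge1$, then $a\le|w|+s^2-1$, so the bracket is at most $\frac{|w|}{p-1}$. If $s<1$, then $a\le|w|$ and $1-s^2\le\frac{k-s^2}k\le\frac{|w|}k$. In both cases the bracket is at most $(\frac1{p-1}+\frac1k)|w|$. Since $k>d$, we can choose $p_0$ and $\delta$ with $\frac1{p_0-1}+\frac1k\le\frac{1-\delta}d$. This proves \eqref{CLAIM}.

It remains to estimate the terms of \eqref{SUM} that contain $\nabla\zeta$. By \eqref{DIFF}, \eqref{QEST} and \eqref{STR},
\begin{align*}
\frac2\e|\Theta_+-\Theta_-|\,|\zeta b\cdot\nabla\zeta|
&\le\frac{\delta\vartheta w^2}{d^2\e^2}N\zeta^2+\frac{4d^2}\delta\vartheta s^2N|\nabla\zeta|^2\\
&\le\delta N\Q\zeta^2+Cp\,a^{p-1}(a+k)|\nabla\zeta|^2 .
\end{align*}
Young's inequality also gives
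\[
2\Theta'_\pm|\zeta\nabla z_\pm\cdot\nabla\zeta|\le\tfrac12\Theta''_\pm|\nabla z_\pm|^2\zeta^2+4a^p|\nabla\zeta|^2 .
\]
Finally, $z=\max\{z_+,z_-\}$ implies $\sum_\pm\Theta''_\pm|\nabla z_\pm|^2\ge2|\nabla a^{p/2}|^2$ almost everywhere. Inserting these bounds and \eqref{CLAIM} into \eqref{SUM} yields \eqref{CACC}.
\end{proof}

\begin{lemma}\label{LEM5}
Let $P$ be admissible. Every smooth solution of \eqref{GEN} in $B_R$ satisfies
\[
\sup_{B_{R/2}}z\le C\Big(1+\fint_{B_R}z\Big),
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
We take $k$ as in Lemma~\ref{LEM4}(i) and set $Y=\max\{a,k\}$. Then $z\le2Y\le2(z+k)$, and \eqref{CACC} gives
\[
\int|\nabla Y^{p/2}|^2\zeta^2\le Cp\int Y^p|\nabla\zeta|^2\qquad\text{for all }p\ge p_0 .
\]
This inequality is invariant under dilations, so we may assume $R=1$. Moser's iteration yields
\[
\sup_{B_r}Y\le C(r'-r)^{-\sigma}\|Y\|_{L^{p_0}(B_{r'})},\qquad\tfrac12\le r<r'<1,
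\]
with $\sigma=\sigma(d)$. The usual interpolation over the radii lowers the exponent $p_0$ to $1$; see the proof of \cite[Theorem~4.1]{HL11}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM2}]
\emph{Step 1: smoothness.} In this step $\e$ is fixed, and constants may depend on $\e$ and $u$. Let $B$ be a ball with $\overline B\subset\Omega$, so small that
\[
\int_B|\nabla\phi|^2\le\frac{\e^2}4\int_B|\Delta\phi|^2\qquad\text{for all }\phi\in H^2_0(B).
\]
Write $W(s)=(1-s^2)^2$ and $I(v)=\int_B\e^2|\Delta v|^2+W(|\nabla v|)$. Any $\phi\in H^2_0(B)\cap W^{1,4}(B)$ may be used as a test function in \eqref{AG}, by extension and mollification. Since $W(|\xi|)+2|\xi|^2=1+|\xi|^4$ is convex, we get
\begin{equation}\label{UNIQ}
I(u+\phi)-I(u)\ge\int_B\e^2|\Delta\phi|^2-2|\nabla\phi|^2\ge\frac{\e^2}2\int_B|\Delta\phi|^2 .
\end{equation}
Thus $u$ is the only minimizer of $I$ in $u+H^2_0(B)$.

Fix a smooth function $\eta:[0,\infty)\to[0,1]$ with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. For $j\ge2$, define $P_j$ by $P_j(0)=0$ and
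\[
P_j'(s)=2s\exp\Big(-\frac{d-1}d\int_0^s\eta\Big(\frac rj\Big)\frac{dr}r\Big).
\]
Then $sP_j''/P_j'\in[\frac1d,1]$, so $P_j$ is admissible, and $4s-4\le P_j(s)\le s^2$. Let $A_j$ be given by \eqref{GEN}, and let $W_j(s)=1+\int_0^s2rA_j(r)\,dr$. We have
\[
0\le W_j\le W,\qquad W_j=W\ \text{ on }[0,j],\qquad|A_j(s)|\le C_j(1+s^{2/d}).
\]
Since $H^2(B)$ embeds compactly into $W^{1,2+2/d}(B)$, the functional
\[
I_j(v)=\int_B\e^2|\Delta v|^2+W_j(|\nabla v|)
\]
has a minimizer $u_j$ in $u+H^2_0(B)$. It solves \eqref{GEN} with $A=A_j$, and it is smooth in $B$ by Lemma~\ref{LEM2}.

From $I_j(u_j)\le I_j(u)\le I(u)$ we see that $u_j$ is bounded in $H^2(B)$. Along a subsequence, $u_j\rightharpoonup v\in u+H^2_0(B)$ and $\nabla u_j\to\nabla v$ almost everywhere. Weak lower semicontinuity and Fatou's lemma give $I(v)\le I(u)$, so $v=u$ by \eqref{UNIQ}. On the ball of half the radius, Lemma~\ref{LEM5} gives
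\[
4|\nabla u_j|-4\le C\Big(1+\fint_B|\nabla u_j|^2+\e|\Delta u_j|\Big)\le C ,
\]
uniformly in $j$. Hence $\nabla u$ is locally bounded in $\Omega$, and $u$ is smooth by Lemma~\ref{LEM2}.

\emph{Step 2: the estimates.} Lemma~\ref{LEM5} with $P(s)=s^2$ now gives \eqref{INT1}. For \eqref{INT2}, let $x_0$ be the centre of $B_R$, and assume that $m=\osc_{B_R}u$ is finite. Let $\zeta$ be a standard cutoff function in $B_R$ with $\zeta=1$ on $B_{R/2}$. Testing \eqref{AG} with $(u-u(x_0))\zeta^4$ gives
\[
\int(w^2+2s^4)\zeta^4\le C\int s^2\zeta^4+\frac mR(s^3+s)\zeta^3+|w|\zeta^2\Big(\frac\e Rs\zeta+\frac{\e m}{R^2}\Big).
\]
By Young's inequality,
\[
\fint_{B_{R/2}}z^2\le C\Big(1+\frac{\e^4+m^4}{R^4}\Big).
\]
Together with \eqref{INT1} on $B_{R/2}$, this proves \eqref{INT2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM3}]
In both cases, $u$ is smooth in the interior by Theorem~\ref{THM2}, and $z$ attains its maximum. Suppose that this maximum exceeds $d$.

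In case (i), Proposition~\ref{PROP1} shows that $u$ is affine, contrary to the hypothesis. In case (ii), convexity and $\partial_\nu u=0$ give $\partial_\nu|\nabla u|^2\le0$, so $\partial_\nu z_\pm\le0$ on $\partial\Omega$. By Proposition~\ref{PROP1}, $u$ is again affine. The condition $\partial_\nu u=0$ then makes $u$ constant, so that $z\equiv0$, a contradiction.
\end{proof}

\section{Small-$\e$ asymptotics}\label{SEC5}

Theorem~\ref{THM4} rests on case (ii) of Lemma~\ref{LEM4}, in which the level $k$ may be arbitrarily close to $d$. We first show that the excess of $z$ over such a level is controlled by a power of the energy.

\begin{lemma}\label{LEM6}
Let $k>d$, and let $u$ be a smooth solution of \eqref{AG} with $z\le M$ in $B_R$. There are $\gamma=\gamma(d,k)>0$ and $C=C(d,k,M,R)$ such that
\[
\sup_{B_{R/2}}z\le k+C\Big(\int_{B_R}(z-1)^2\Big)^\gamma .
\]
\end{lemma}

\begin{proof}
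Let $a$ and $p_0$ be as in Lemma~\ref{LEM4}(ii), and let $\kappa=\frac d{d-1}$. Define
\[
r_i=\frac R2(1+2^{-i}),\qquad q_0=p_0,\qquad q_{i+1}=\kappa(q_i+1),\qquad I_i=\int_{B_{r_i}}a^{q_i}.
\]
Then $q_i+d=\kappa^i(p_0+d)$. We apply \eqref{CACC} with $p=q_i+1$ and a cutoff function between $B_{r_{i+1}}$ and $B_{r_i}$. Since $a\le M$, Sobolev's inequality gives
\[
I_{i+1}^{1/\kappa}\le C^{i+1}I_i .
\]
Iterating, we find $I_i^{\kappa^{-i}}\le CI_0$ for all $i$. Letting $i\to\infty$ yields
\[
\Big(\sup_{B_{R/2}}a\Big)^{p_0+d}\le C\int_{B_R}a^{p_0}\le C\int_{B_R}(z-1)^2 ,
\]
where we used $a\le\min\{M,|z-1|\}$ and $p_0\ge2$. The lemma follows with $\gamma=1/(p_0+d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM4}]
Let $z_\e=|\nabla u_\e|^2+\e|\Delta u_\e|$. By hypothesis,
\[
\int_\Omega(z_\e-1)^2\le2\e E_\e(u_\e)\to0\qquad\text{as }\e\to0 .
\]
Let $B_{2R}\subset\Omega$. By Theorem~\ref{THM2}, $u_\e$ is smooth, and $z_\e$ is bounded in $B_R$ uniformly for small $\e$. Lemma~\ref{LEM6} then gives
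\[
\limsup_{\e\to0}\ \sup_{B_{R/2}}z_\e\le k\qquad\text{for every }k>d .
\]
We let $k$ decrease to $d$ and cover $K$ by finitely many such balls $B_{R/2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN59} S. Agmon, A. Douglis and L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions. I}, Comm. Pure Appl. Math. 12 (1959), 623--727.

\bibitem{AKL21} J. Ahn, K. Kang and J. Lee, \emph{Global well-posedness of logarithmic Keller--Segel type systems}, J. Differential Equations 287 (2021), 185--211.

\bibitem{ADM99} L. Ambrosio, C. De Lellis and C. Mantegazza, \emph{Line energies for gradient vector fields in the plane}, Calc. Var. Partial Differential Equations 9 (1999), 327--355.

\bibitem{AG87} P. Aviles and Y. Giga, \emph{A mathematical problem related to the physical theory of liquid crystal configurations}, Proc. Centre Math. Anal. Austral. Nat. Univ. 12 (1987), 1--16.

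\bibitem{AG99} P. Aviles and Y. Giga, \emph{On lower semicontinuity of a defect energy obtained by a singular limit of the Ginzburg--Landau type energy for gradient fields}, Proc. Roy. Soc. Edinburgh Sect. A 129 (1999), 1--17.

\bibitem{BBH94} F. Bethuel, H. Brezis and F. H\'elein, \emph{Ginzburg--Landau Vortices}, Birkh\"auser, Boston, 1994.

\bibitem{BCS24} L. Bronsard, A. Colinet and D. Stantejsky, \emph{A priori $L^\infty$-bound for Ginzburg--Landau energy minimizers with divergence penalization}, preprint, 2024.

\bibitem{CD07} S. Conti and C. De Lellis, \emph{Sharp upper bounds for a variational problem with singular perturbation}, Math. Ann. 338 (2007), 119--146.

\bibitem{DKMO01} A. DeSimone, R. V. Kohn, S. M\"uller and F. Otto, \emph{A compactness result in the gradient theory of phase transitions}, Proc. Roy. Soc. Edinburgh Sect. A 131 (2001), 833--844.

\bibitem{EINP00} N. M. Ercolani, R. Indik, A. C. Newell and T. Passot, \emph{The geometry of the phase diffusion equation}, J. Nonlinear Sci. 10 (2000), 223--274.

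\bibitem{F70} J. Frehse, \emph{On the boundedness of weak solutions of higher order nonlinear elliptic partial differential equations}, Boll. Un. Mat. Ital. (4) 3 (1970), 607--627.

\bibitem{GGS10} F. Gazzola, H.-C. Grunau and G. Sweers, \emph{Polyharmonic Boundary Value Problems}, Lecture Notes in Math. 1991, Springer, Berlin, 2010.

\bibitem{HL11} Q. Han and F. Lin, \emph{Elliptic Partial Differential Equations}, 2nd ed., Courant Lecture Notes 1, Amer. Math. Soc., Providence, 2011.

\bibitem{INN25} R. Ignat, M. Nahon and L. Nguyen, \emph{Minimality of vortex solutions to Ginzburg--Landau type systems for gradient fields in the unit ball in dimension $N\ge4$}, Arch. Ration. Mech. Anal. 249 (2025).

\bibitem{JOP02} P.-E. Jabin, F. Otto and B. Perthame, \emph{Line-energy Ginzburg--Landau models: zero-energy states}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 1 (2002), 187--202.

\bibitem{J26} J. Jiang, \emph{An explicit logistic damping criterion for boundedness in a fully parabolic Keller--Segel system}, arXiv:2608.03869.

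\bibitem{JK00} W. Jin and R. V. Kohn, \emph{Singular perturbation and the energy of folds}, J. Nonlinear Sci. 10 (2000), 355--390.

\bibitem{LQT17} D. Li, Z. Qiao and T. Tang, \emph{Gradient bounds for a thin film epitaxy equation}, J. Differential Equations 262 (2017), 1720--1746.

\bibitem{M21} E. Marconi, \emph{Characterization of minimizers of Aviles--Giga functionals in special domains}, Arch. Ration. Mech. Anal. 242 (2021), 1289--1316.

\bibitem{OG94} M. Ortiz and G. Gioia, \emph{The morphology and folding patterns of buckling-driven thin-film blisters}, J. Mech. Phys. Solids 42 (1994), 531--559.

\bibitem{P07} A. Poliakovsky, \emph{Upper bounds for singular perturbation problems involving gradient fields}, J. Eur. Math. Soc. 9 (2007), 1--43.

\bibitem{W10} M. Winkler, \emph{Boundedness in the higher-dimensional parabolic-parabolic chemotaxis system with logistic source}, Comm. Partial Differential Equations 35 (2010), 1516--1537.

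\end{thebibliography}

\end{document}
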